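\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}\newcommand{\g}{\mathfrak{g}}\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\mathsf{e}}\newcommand{\f}{\mathsf{f}}\newcommand{\ii}{\mathrm{i}}
\newcommand{\Y}{\mathcal{Y}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\bu}{\mathbf{u}}\newcommand{\bw}{\mathbf{w}}\newcommand{\bM}{\mathbf{M}}
\newcommand{\re}{\operatorname{Re}}

\title[Geometric crystals and the periodic Toda lattice]{Affine geometric crystals and the spectrum of the periodic Toda lattice}
\author{Claude}
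\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the joint spectrum of the quantum periodic Toda lattice of an arbitrary simple Lie algebra. The spectrum is simple, and a point $E$ belongs to it if and only if an explicit oper $\nabla_E$ on $\C^\times$, for the Langlands dual Lie algebra, has the same Stokes flag at $0$ and at $\infty$. This extends the quantization conditions of Gutzwiller and Pasquier--Gaudin from type $A$ to all untwisted affine types. It is a case of the analytic Langlands correspondence in which both directions hold for every group.

The main tool is a Baxter operator for each Dynkin node, obtained by integrating over the positive part of an affine geometric crystal. In type $A$, these are Frieden's crystals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Berenstein and Kazhdan introduced geometric crystals as birational models of Kashiwara's crystals \cite{BK}. A positive geometric crystal with a decoration $f$ can be used in two ways. Tropicalizing it gives a combinatorial crystal. Integrating $e^{-f}$ over its positive part gives a Whittaker function, that is, an eigenfunction of the open quantum Toda lattice \cite{Ri,Ch}.

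In affine type $A$, Frieden realized geometric lifts of the Kirillov--Reshetikhin crystals as varieties of matrices in the loop group. He showed that the geometric $R$-matrix refactorizes a product of two such matrices, and he asked for an extension to other types \cite{F1,F2}. The affine counterpart of the open Toda lattice is the periodic Toda lattice. Its spectrum is discrete, and the classical way of finding it uses a separation of variables special to type $A$.

In this paper, we integrate over the analogues of Frieden's varieties to find the spectrum in all types.

\subsection{The periodic Toda lattice}

Let $\g$ be a simple Lie algebra of rank $r$, with Cartan subalgebra $\h$, simple roots $\alpha_1,\dots,\alpha_r$, and highest root $\theta=\sum a_j\alpha_j$. Put $\alpha_0=-\theta$ and $a_0=1$. The Coxeter number is $h=\sum_{j=0}^ra_j$. For a coupling constant $\kappa>0$, the \emph{periodic Toda Hamiltonian} on $L^2(\h_\R)$ is
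\[
H=-\tfrac12\Delta+\sum_{j=0}^ra_jq_j,\qquad q_j=e^{\alpha_j(x)}\ \ (j\neq0),\qquad q_0=\kappa e^{\alpha_0(x)}.
\]
Any positive coefficients in the potential can be brought to this form by translating $x$.

The Langlands dual Lie algebra $\check\g$ has Cartan subalgebra $\h^*$. Let $p_{-1}+\sum_{l=1}^r\C p_l$ be its Kostant slice, with $p_r$ a highest root vector. The coordinates on the slice are invariant polynomials $P_1,\dots,P_r$ on $\h^*$, of degrees $2=d_1\le\dots\le d_r=h$. Give $\partial$ degree $1$ and each $q_j$ degree $2$. There is a unique operator $H_l$ of degree $d_l$ which commutes with $H$ and reduces to $P_l(\partial)$ at $q=0$, and the $H_l$ commute (\cite{Et}; see \S\ref{sec_toda}). The spectral problem is to find those $E\in\C^r$ for which
\begin{equation}\label{eq_system}
H_l\phi=E_l\phi,\qquad l=1,\dots,r,
\end{equation}
has a nonzero square-integrable solution.

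\subsection{Opers and the main theorem}

For $E\in\C^r$, consider the $\check\g$-connection
\begin{equation}\label{eq_oper}
\nabla_E=d+\Big(p_{-1}+\sum_{l=1}^rE_lp_l+\big(z+(-1)^h\kappa z^{-1}\big)p_r\Big)\frac{dz}{z}
\end{equation}
on $\C^\times$. The scale of $p_r$ is fixed in \S\ref{sec_notation}. Order the flat sections on the positive imaginary axis by their growth as $z\to\infty$. This defines a complete flag $B_\infty(E)$, that is, a point of the flag variety of $\check\g$. Growth as $z\to0$ defines a second flag $B_0(E)$.

\begin{thm}\label{thm_main}
Let $\g$ be any simple Lie algebra, $\kappa>0$, and $E\in\C^r$. The system \eqref{eq_system} has a nonzero solution in $L^2(\h_\R)$ if and only if
\[
B_0(E)=B_\infty(E).
\]
The solution is then unique up to a scalar, and these solutions form an orthogonal basis of $L^2(\h_\R)$.
\end{thm}

No reality or genericity assumption is made on $E$. The two flags always differ by an element of an $r$-dimensional group (Lemma \ref{lem_C}), so the condition consists of $r$ holomorphic equations in $r$ unknowns.

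\begin{ex}
For $\g=\mathfrak{sl}_n$, the connection \eqref{eq_oper} is equivalent to a scalar equation
\[
\prod_{a=1}^n(z\partial_z-\sigma_a)\,\psi=\big(z+(-1)^n\kappa z^{-1}\big)\psi .
\]
The theorem asks for a solution with the fastest possible decay at both ends. The Mellin transform of this equation is Baxter's difference equation.
\end{ex}

\subsection{Geometric crystals and Baxter operators}

For each node $k$ and each $t\in\C^\times$, we consider a variety $\X_k(t)$ of rational loops $g(z)$ with one singular point in $\C^\times$, at $z=t$. It carries a decoration $f$, a weight map $\gamma$, and functions $\varphi_0,\dots,\varphi_r$. For $t$ on one of the two real half-lines, it has a positive part $\X_k(t)_{>0}\cong\R_{>0}^N$ with coordinates $b_1,\dots,b_N$. Define
\begin{equation}\label{eq_Q}
Q_k(t)\phi(x)=\int_{\X_k(t)_{>0}}\exp\Big(-f(g)-\sum_{j=0}^rq_j(x)\varphi_j(g)\Big)\,\phi\big(x+\log\gamma(g)\big)\,\Omega .
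\end{equation}
Here $\Omega$ is a certain monomial times $\prod db_m/b_m$ (see \S\ref{sec_baxter}).

\begin{thm}\label{thm_Q}
The $Q_k(t)$ are bounded operators on $L^2(\h_\R)$, and they commute for all $k$ and $t$. On an $L^2$ solution of \eqref{eq_system}, $Q_k(t)$ acts by a scalar which is not identically zero in $t$. Up to a power of $t$, this scalar is a component of a flat section of $\nabla_E$ in a fundamental representation, and this section has the fastest possible decay at both $0$ and $\infty$.
\end{thm}

The commutativity is an analytic form of the geometric $R$-matrix: the exponent in $Q_k(t)Q_{k'}(t')$ depends only on the product $gg'$, which is what Frieden's map preserves.

Theorem \ref{thm_Q} gives the ``only if'' half of Theorem \ref{thm_main}. For the other half, we show that the decaying solutions of \eqref{eq_system} define an action of the affine Weyl group on the space of all solutions. An eigenfunction exists when the translations act trivially. At small coupling the eigenvalues are dense enough that the first half of the theorem identifies the translations with the connection matrix of $\nabla_E$. We then continue this identity analytically.

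\subsection{Earlier work and further directions}

In type $A$, the quantization conditions are due to Gutzwiller, Sklyanin, and Pasquier--Gaudin \cite{Gu,Sk,PG}, with later contributions in \cite{KL,An,KT}. They were recast as a connection problem for opers in \cite{BRT}. For one-row crystals, \eqref{eq_Q} is the operator of \cite{PG}. Gerasimov--Lebedev--Oblezin found Baxter operators for the classical series \cite{GLO}, and Goodman--Wallach studied Floquet solutions of \eqref{eq_system} \cite{GW}. An exact description of the spectrum for every gauge group is part of the program of Nekrasov and Shatashvili \cite{NS}. We know of no earlier version of either theorem for general $\g$.

We borrow several ideas. Affine geometric crystals for all nodes were conjectured in \cite{KNO}; for recent work at cominuscule nodes, see \cite{Dec}. The varieties $\X_k(t)$ occur in the Hecke correspondences of Heinloth--Ng\^o--Yun \cite{HNY}, which Lam--Templier identified with geometric crystals in the minuscule case \cite{LT}. The derivation of a differential equation for a Hecke operator from the theorems of Beilinson--Drinfeld is due to Etingof--Frenkel--Kazhdan \cite{EFK}; for irregular level structures, compare \cite{Zh}. Subdominant solutions in fundamental representations appear in \cite{MRV}, and Steinberg's section is used for Stokes data in \cite{GH}.

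We do not treat twisted affine types. We also do not compare the convergent series in \eqref{eq_hol} with the instanton series of \cite{NS}.

\subsection{Organization}

Section \ref{sec_back} contains background on opers and the Toda Hamiltonians. In \S\ref{sec_crystals}, we construct the positive part of $\X_k(t)$ and compute the minimum of its decoration. Theorem \ref{thm_Q} is proved in \S\ref{sec_baxter}. In \S\ref{sec_infinity}, we study \eqref{eq_system} at infinity, and in \S\ref{sec_converse} we finish the proof of Theorem \ref{thm_main}.

\subsection{Notation}\label{sec_notation}

Let $G$ be the adjoint group of $\g$, split over $\R$, with maximal torus $T$ and Weyl group $W$. Put $I=\{1,\dots,r\}$ and $\hat I=I\cup\{0\}$. We write $Q,P$ for the root and weight lattices, $Q^\vee,P^\vee$ for the coroot and coweight lattices, and $\varpi_k$ for the fundamental coweights. The invariant form with $(\theta,\theta)=2$ identifies $\h$ with $\h^*$, so the $P_l$ are also invariant polynomials on $\g$. The dual group $\check G\supset\check T$ is simply connected, and $V_k$ is its representation of highest weight $\varpi_k$.

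Let $\top$ be the Chevalley anti-involution, extended to loops by $z\mapsto z^{-1}$. Let $\e_j\in\g[z^{\pm1}]$ be a real root vector for $\alpha_j$, multiplied by $z$ if $j=0$. Put $\f_j=\e_j^\top$, and scale so that $(\e_j,\f_j)=a_j$. Then
\[
\e=\sum_{j\in\hat I}\e_j\qquad\text{and}\qquad\f=\sum_{j\in\hat I}\f_j
\]
commute. We normalize $p_r$ by $P_r(\e(z))=z$.

Let $U^+\subset G[[z]]$ and $U^-\subset G[[z^{-1}]]$ be the pro-unipotent radicals of the opposite Iwahori subgroups. They have characters $\chi_j^\pm$, where $\chi_j^+(n)$ is the constant term of $(\f_j,\log n)$, and $\chi_j^-(n)$ is that of $(\e_j,\log n)$.

\section{Opers and the Toda Hamiltonians}\label{sec_back}

\subsection{The Coxeter plane}

The element $\e(z)$ is conjugate to $z^{1/h}\xi$, where $\xi\in\h$ is regular and is an $e^{2\pi\ii/h}$-eigenvector of a Coxeter element \cite{Ko}. So $\xi_\vartheta=\re(e^{\ii\vartheta/h}\xi)$ moves in the Coxeter plane. Since $\e(1)$ is real, $\bar\xi\in W\xi$, and hence $\xi_0$ is singular if $r>1$. By Steinberg's description of the plane \cite{St1}, $\xi_\vartheta$ is regular for $\vartheta\notin\pi\Z$. As $\vartheta$ passes through a multiple of $\pi$, it crosses the mutually orthogonal walls labeled by one color class of the bipartite Dynkin diagram, and the two classes alternate. (For $r=1$, one class is empty.) Put
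\[
\ell_k=\max_{w\in W}|(w\varpi_k,\xi)| .
\]

\begin{lem}\label{lem_cox}
Let $\xi'=e^{\ii\vartheta/h}\xi$, and suppose $\xi_\vartheta\ne0$.
\begin{enumerate}
\item If $\nu\in W\varpi_k$ lies in a closed chamber containing $\xi_\vartheta$, then $|(\nu,\xi')|=\ell_k$.
\item At most one weight $\nu$ of $V_k$, counted with multiplicity, has $(\nu,\xi_\vartheta)\ge\ell_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the weights of $V_k$ that maximize $(\cdot,\xi_\vartheta)$. For $\vartheta\notin\pi\Z$ there is one. For $\vartheta\in\pi\Z$ they are the maximizers on the two sides, which are equal or differ by a root of $\check\g$. As $\vartheta$ varies, they form one orbit of the dihedral group of the plane. This group preserves $|(\cdot,\xi)|$, and a weight of maximal modulus belongs to the orbit. This proves (1). A weight as in (2) is a maximizer with $(\nu,\xi')=\ell_k$, and distinct maximizers have distinct values because $\xi$ is regular.
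\end{proof}

\subsection{Stokes flags}\label{sec_stokes}

Put $\zeta=z^{1/h}$. A gauge transformation by the principal cocharacter turns $\nabla_E$ into $d+(h(p_{-1}+p_r)+O(\zeta^{-1}))d\zeta$, and $p_{-1}+p_r$ is conjugate to $\xi$. By the theory of such singular points \cite{Bo}, near any direction there is a flat frame in which vectors of weight $\nu$ have size
\begin{equation}\label{eq_growth}
\exp\big(-h|z|^{1/h}(\nu,\xi_{\arg z})+O(\log|z|)\big),\qquad z\to\infty .
\end{equation}
The same holds at $0$, with $\kappa/z$ in place of $z$. The flags $B_\infty$ and $B_0$ are defined by the chambers containing $\xi_{\pm\pi/2}$. Each is the same for all directions in the upper half-plane, and depends holomorphically on the parameters.

Let $M\in\check G$ be the clockwise monodromy of $\nabla_E$.

\begin{lem}\label{lem_C}
The element $M$ is regular. There is a unique $C\in\check G_{\rm ad}$ which centralizes $M$ and takes $B_\infty$ to $B_0$. It depends holomorphically on the parameters.
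\end{lem}

\begin{proof}
Crossing a real half-line changes either Stokes flag by the relative position $\prod s_j$, the product over one color class. The class is the same at $0$ and at $\infty$. So $(B_\infty,MB_\infty)$ and $(B_0,MB_0)$ have the same relative position, a Coxeter element $c$.

Let $B=\check TN$ be a Borel subgroup, and let $\Sigma\subset N\dot cN$ be Steinberg's section. It consists of regular elements and maps isomorphically to $\check T/W$, and conjugation gives $N\times\Sigma\cong N\dot cN$ \cite{St2,HL}. The map $1-c:\check T_{\rm ad}\to\check T$ is an isomorphism, so $B_{\rm ad}\times\Sigma\cong B\dot cB$. Hence the variety of pairs $(M,B')$ with $(B',MB')$ in position $c$ is equivariantly isomorphic to $\check G_{\rm ad}\times\check T/W$. The lemma follows.
\end{proof}

We call $C$ the \emph{connection matrix}. The condition of Theorem \ref{thm_main} is $C=1$.

\subsection{The Toda Hamiltonians}\label{sec_toda}

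Let $u$ be a formal coordinate, $\hat\g$ the critical central extension of $\g((u))$, and $\mathfrak l=\hat\g\rtimes\operatorname{Der}\C[[u]]$. Let $\mathfrak z$ be the endomorphism algebra of the vacuum module. It acts on the $\g[[u]]$-invariants of any smooth $\hat\g$-module. Let $\Gr$ be the affine Grassmannian of $G$, $\Gr_\mu$ the orbit of $u^\mu$, and $\mathcal L$ the critical line bundle. Let $\mathcal I_\mu$ be the intersection cohomology right $D$-module of $\Gr_\mu$, tensored with $\mathcal L^{-1}$.

\begin{thm}[Feigin--Frenkel \cite{FF}, Beilinson--Drinfeld {\cite[\S\S5.4--5.6, 8.1]{BD}}; see also \cite{Ra,EFK}]\label{thm_BD}\
\begin{enumerate}
\item The algebra $\mathfrak z$ is equivariantly isomorphic to the algebra of functions on $\check\g$-opers on the disc. On symbols, this is the Chevalley isomorphism.
\item The $\mathfrak z$-module $\mathcal V_\mu=\Gamma(\Gr,\mathcal I_\mu)^{\g[[u]]}$, with its action of $\operatorname{Der}\C[[u]]$, is the bundle associated with the universal oper and the irreducible representation of extremal weight $\pm\mu$. (The sign is a convention, independent of $\mu$.)
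\item The restriction of $\mathcal L$ to $\Gr_\mu$ is the canonical bundle. The resulting nowhere vanishing section of $\mathcal I_\mu$ over $\Gr_\mu$ extends to an element $m_0\in\mathcal V_\mu$.
\end{enumerate}
\end{thm}

Let $K^\pm\subset U^\pm$ be the common kernel of the $\chi_j^\pm$, and let
\[
\Y=G[z^{\pm1}]\backslash\big(G((z))/K^+\times G((z^{-1}))/K^-\big)
\]
be the stack of $G$-bundles on $\mathbb P^1$ with these level structures. The pairs $(e^{-x}n_+,n_-)$ with $n_\pm\in U^\pm$ form an open subscheme $\Y^\circ\cong T\times\C^{2r+2}$, with coordinates $x$ and $s_j^\pm=\chi_j^\pm(n_\pm)$.

Let $\tilde\Y$ classify a point of $\Y^\circ$, a point $t\in\C^\times$, a formal coordinate at $t$, and a formal trivialization of the bundle at $t$. The Lie algebra $\mathfrak l$ acts on sections of the pullback to $\tilde\Y$ of the bundle of half-densities \cite{BD,FB}. So $\mathfrak z$ acts on half-densities on $\Y^\circ$ by commuting differential operators. Write opers in the form $d+(p_{-1}+\sum S_lp_l)\,d\log z$. Then $S_l(t)$ becomes an operator of order $d_l$, which is a Laurent polynomial in $t$. We apply it to
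\begin{equation}\label{eq_Phi}
\Phi=\exp\Big(\kappa s_0^++\sum_{j\in I}s_j^++\sum_{j\in\hat I}s_j^-\Big)\,\phi(x)\,e^{\varrho(x)}\sqrt{dx\,ds^+ds^-}.
\end{equation}

\begin{prop}\label{prop_toda}
For a suitable $\varrho\in\h_\R^*$, the operator $S_l(t)$ acts on $\phi$ as
\[
H_l+\delta_{lr}\big(t+(-1)^h\kappa t^{-1}\big).
\]
The top-degree part of this operator is $P_l\big(p+\e(t)-\sum q_j\f_j(t)\big)$, where $p$ is the symbol of $\partial$.
\end{prop}

\begin{proof}
The operator $S_l(t)$ commutes with the groups $TU^\pm/K^\pm$, which change the level structures. So it is a polynomial of degree $d_l$ in $\partial$, $\mu_j^+=e^{\alpha_j(x)}\partial/\partial s_j^+$, and $\mu_j^-=\partial/\partial s_j^-$. Its symbol is $P_l$ of the Higgs field $p+\sum\mu_j^-\e_j-\sum\mu_j^+\f_j$. (The overall sign of the Higgs field can be changed by the Chevalley involution of $\check\g$, and we fix it in this way.)

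The operator is also equivariant for the diagonal torus and for rotation of $z$. So a term containing $t^m\prod(\mu_j^-)^{n_j}(\mu_j^+)^{n_j'}$ has $n_j-n_j'=ma_j$, and its degree is at least $|m|h$. The terms with $m\neq0$ therefore occur only for $l=r$, and are read off from the symbol. The terms with $m=0$ form a polynomial $H_l$ in $\partial$ and the products $\mu_j^+\mu_j^-$, which act as $q_j$.

At $\mu^\pm=0$ we are computing the action of the center on highest weight vectors at $z=0$. This is given by the Harish-Chandra homomorphism \cite[Ch.~9]{Fr}. So $H_l|_{q=0}=P_l(\partial)$, after a shift of $\partial$ that is absorbed by $\varrho$. In particular $H_1$ is a multiple of $H$.
\end{proof}

Regard the $q_j$ as independent variables, with $\kappa=\prod q_j^{a_j}$. If an operator commutes with $H$, its terms $q^nD(\partial)$ of lowest order in $q$ commute with $\Delta$, so $q^n$ is a power of $\kappa$. Hence such an operator of degree less than $2h$ is determined by its value at $q=0$. This gives the uniqueness of $H_l$. It also shows that the formal adjoint of $H_l$ is a polynomial in $H_1,\dots,H_r$.

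The potential grows exponentially in all directions. So $H$ has compact resolvent, and its eigenfunctions and their derivatives decay faster than any exponential \cite{Ag}. The $H_l$ act on each eigenspace as commuting normal operators. Therefore $L^2(\h_\R)$ has an orthogonal basis of joint eigenfunctions.

\section{Affine geometric crystals}\label{sec_crystals}

\subsection{Main definitions}

Fix $k\in I$, and put $\lambda=\varpi_k$. In the extended affine Weyl group write $z^{-\lambda}=w\tau$, where $w$ is in the affine Weyl group and $\tau$ has length zero. The length of $w$ is $N=\dim\Gr_{-\lambda}$. We lift $\tau$ to the element of $G(\R[z^{\pm1}])$ which permutes the $\e_j$, and hence the $\f_j$. (The torus lets us arrange this for $j\ne0$. Invariance of $P_r$ then gives it for $j=0$.)

\begin{defn}
Let $\X_k(t)$ be the set of $g\in G(\C[z^{\pm1},(z-t)^{-1}])$ such that
\begin{itemize}
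\item at $0$, $g=n_+\gamma$ with $n_+\in U^+$ and $\gamma=\gamma(g)\in T$;
\item at $\infty$, $g=n_-\tau$ with $n_-\in U^-$;
\item at $t$, the coset $gG[[z-t]]$ lies in $\Gr_{-\lambda}$.
\end{itemize}
Put $f(g)=\sum_j\chi_j^-(n_-)$, $\varphi_j(g)=\chi_j^+(n_+)$, and $\gamma_j=\gamma^{\alpha_j}$.
\end{defn}

Two elements with the same coset differ by an element of $G[z^{\pm1}]\cap TU^+\cap U^-=\{1\}$. So the coset identifies $\X_k(t)$ with a subset of $\Gr_{-\lambda}$, which is open because $\Y^\circ$ is open. For $\g=\mathfrak{sl}_n$, these loops are Frieden's matrices $g(N|t)$, up to transposition and normalization.

Let $y_j(c)=\exp(c\f_j/a_j)$. A computation in $SL_2$ gives the operators of Berenstein and Kazhdan. With $D=1+c\varphi_j(\alpha_j,\alpha_j)/2a_j\neq0$, the loop $g^c=y_j(c)\,g\,y_j(-c\gamma_j/D)$ lies in $\X_k(t)$, and
\begin{equation}\label{eq_move}
\gamma(g^c)=\alpha_j^\vee(D)^{-1}\gamma(g),\qquad f(g^c)=f(g)+c-c\gamma_j/D .
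\end{equation}

\subsection{A parametrization}

Choose a reduced word $w=s_{i_1}\cdots s_{i_N}$. For $b\in(\C^\times)^N$ put $y=y_{i_1}(b_1)\cdots y_{i_N}(b_N)$. Let $N_\lambda\subset G$ be the unipotent group with roots $-\alpha$, for $\alpha(\lambda)>0$. Let $\mathcal N\subset N_\lambda[z]$ be the group with affine roots $-\alpha+n\delta$, for $1\le n\le\alpha(\lambda)$. The Bruhat decomposition gives
\[
y\tau=p\,z^{-\lambda}\beta,\qquad p\in\mathcal N,\quad\beta\in G[z^{\pm1}]\cap TU^+,
\]
and $b\mapsto p$ is an open embedding.

Every element of $z^{-\lambda}N_\lambda[[z^{-1}]]z^{\lambda}$ factors uniquely in $N_\lambda[[z^{-1}]]\cdot\mathcal N$. This group and its subgroup $N_\lambda[[z^{-1}]]$ are normalized by $d=(1-t/z)^\lambda$. So we can write $d^{-1}pd=p_-^{-1}p_+$ with $p_-\in N_\lambda[[z^{-1}]]$, and $p\mapsto p_+$ is a bijection of $\mathcal N$. Define
\begin{equation}\label{eq_chart}
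g(b)=p_+(z-t)^{-\lambda}\beta=p_-d^{-1}y\tau .
\end{equation}

\begin{ex}
For $\g=\mathfrak{sl}_2$, we get the one-row matrix $g(b)=\begin{pmatrix}b&1\\z&t/b\end{pmatrix}$, with $f=b+t/b$, $\varphi_1=b/t$, and $\varphi_0=1/b$.
\end{ex}

\begin{lem}\label{lem_chart}
The map $b\mapsto g(b)$ is an open embedding into $\X_k(t)$. Moreover:
\begin{enumerate}
\item There are a sign $\epsilon_k$ and a nonzero Laurent polynomial $\Pi$ with non-negative coefficients such that
\[
f(g(b))=b_1+\dots+b_N+\epsilon_kt\,\Pi(b).
\]
\item Up to a factor independent of $b$, $\gamma(g(b))=\prod_m\beta_m^\vee(b_m)$, where the $\beta_m$ are roots with $\beta_m(\lambda)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
The first expression in \eqref{eq_chart} verifies the conditions at $0$ and $t$, and the second verifies the condition at $\infty$. Suppose $p_+$ and $p_+'$ give the same coset at $t$. The $(-\alpha)$-coordinate of $p_+^{-1}p_+'$ has degree at most $\alpha(\lambda)$ and is divisible by $z(z-t)^{\alpha(\lambda)}$, so it vanishes. Thus the map is injective. It is an open embedding because both varieties are smooth of dimension $N$.

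The $(-\alpha_k)$-coordinate of $p$ has the form $c(b)z$. That of $d^{-1}pd$ is $c(b)(z-t)$, so that of $p_-$ is $c(b)t$. With a suitable scaling of the coordinate, $f=\sum b_m+c(b)t$.

Let $j=\tau(k)$, so that $w$ sends the $j$th affine simple root to $\alpha_k-\delta$. In the affine module of highest weight $\Lambda_j$, the vector $yv_{\Lambda_j}$ is a monomial in $b$ times $pv_{w\Lambda_j}$. The root $\delta-\alpha_k$ is not a sum of several roots of $\mathcal N$. Hence $c(b)$ is a nonzero real constant times the ratio of the coefficients of $v_{ws_j\Lambda_j}$ and $v_{w\Lambda_j}$ in $yv_{\Lambda_j}$. An extremal coefficient of $yv_{\Lambda_j}$ is a polynomial in $b$ whose coefficients all have the same sign. This follows from positivity of the canonical basis \cite[14.4.11, 14.4.13]{Lu} in the symmetric case, and by folding in general. This proves (1).

The torus part of $\beta$ is a constant times the product of the coroots of the inversions $\tau^{-1}s_{i_N}\cdots s_{i_{m+1}}\alpha_{i_m}$, evaluated at $b_m$. These are the affine roots $\alpha+n\delta$ with $0\le n<\alpha(\lambda)$, which gives (2).
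\end{proof}

\subsection{Positivity}

From now on $\epsilon_kt>0$. Let $\X_k(t)_{>0}$ be the image of $\R_{>0}^N$. For $s>0$, the automorphism $\e_j\mapsto s^{-1}\e_j$, $\f_j\mapsto s\f_j$ of the loop group acts by
\begin{equation}\label{eq_scale}
(t,\ b,\ f,\ \varphi_j,\ \gamma)\longmapsto(s^ht,\ sb,\ sf,\ s^{-1}\varphi_j,\ \gamma).
\end{equation}
So in the rest of this section we take $t=\epsilon_k$.

\begin{prop}\label{prop_pos}
The set $\X_k(t)_{>0}$ is a connected component of the real points of $\X_k(t)$. On it we have $\varphi_j\ge0$ and $\gamma_j>0$ for all $j\in\hat I$, and
\begin{equation}\label{eq_proper}
f\ge\varepsilon\max_m(b_m+b_m^{-1})^\varepsilon
\end{equation}
for some $\varepsilon>0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_chart}, the set is open, and on it
\begin{equation}\label{eq_bounds}
0<b_m\le f,\qquad \exp(\lambda,\log|\gamma|)={\rm const}\cdot\prod b_m^{n_m}\quad\text{with all }n_m>0 .
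\end{equation}
Along a sequence converging in $\X_k(t)$, the coordinates $b$ therefore stay in a compact subset of $\R_{>0}^N$. So the set is also closed.

It follows that $g^c$ is positive whenever $g$ is positive, $c$ is real, and $D>0$. In particular $f(g^c)>0$. Now use \eqref{eq_move}. If $\varphi_j<0$, letting $c\to-\infty$ gives a contradiction. If $\varphi_j=0$, we must have $\gamma_j=1$. If $\varphi_j>0$, letting $D\downarrow0$ shows that $\gamma_j>0$.

In either of the last two cases we can choose $c$ with $D=\gamma_j$. This preserves $f$ and replaces $\gamma$ by $s_j\gamma$. So \eqref{eq_bounds} gives $\exp(w'\lambda,\log\gamma)\le{\rm const}\cdot f^{n}$ for all $w'\in W$, where $n=\sum n_m$. The product of these quantities over $W$ is $1$. Hence $f$ is bounded below, and $\prod b_m^{n_m}$ is at least a constant times a negative power of $f$. Together with $b_m\le f$, this gives \eqref{eq_proper}.
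\end{proof}

\subsection{The minimum of the decoration}

\begin{prop}\label{prop_min}
The function $f$ has a unique minimum $g_*$ on $\X_k(t)_{>0}$. We have $\gamma(g_*)=1$ and $f(g_*)=h\ell_k$. Moreover, $\sum q_j\varphi_j\ge h\ell_k\kappa^{1/h}$ on $\X_k(t)_{>0}$.
\end{prop}

\begin{proof}
The function $f$ is proper, and strictly convex in $\log b$, so $g_*$ exists and is unique. Left multiplication by $\f$ on $\Gr_{-\lambda}$ is the vector field $\dot g=\f g-g\sum\gamma_j\f_j$. By \eqref{eq_move} and the inequality of the means,
\[
\dot f=\sum_ja_j(1-\gamma_j)\le0,
\]
since $\prod\gamma_j^{a_j}=1$. Equality holds only if $\gamma=1$. So $g_*$ is a stable fixed point of the flow, $\gamma(g_*)=1$, and $g_*$ commutes with $\f$.

Let $g\in\X_k(t)$ be any point commuting with $\f$. Then $g(z)$ lies in the maximal torus centralizing $\f(z)$ and $\e(z)$. Near $t$ it is $(z-t)^{-\nu}$ times a regular element, where $\nu$ is a cocharacter of this torus conjugate to $\lambda$. Let $\mathsf d=hz\partial_z+\operatorname{ad}\rho^\vee$ be the principal derivation, which annihilates $\tau$. The form $(\e,\mathsf dg\cdot g^{-1})\,dz/z$ has residues $0$, $f(g)$, and $-h(\nu,\e(t))$ at $0$, $\infty$, and $t$. The residue theorem, applied to this form and to its analogue for $\f$, gives
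\begin{equation}\label{eq_res}
f(g)=h(\nu,\e(t)),\qquad\sum_j\varphi_j(g)=h(\nu,\f(t)).
\end{equation}
Since $t=\pm1$, the commuting elements $\e(t)$ and $\f(t)$ are adjoint. So their eigenvalues are complex conjugate.

At $g_*$, the linearized flow has eigenvalues $\alpha(\f(t))$, for the roots with $\alpha(\nu)<0$. By stability, these have non-positive real part. So $\nu$ and $\re\e(t)$ lie in a common closed chamber. As $f(g_*)>0$, Lemma \ref{lem_cox}(1) shows that both quantities in \eqref{eq_res} equal $h\ell_k$.

The map $g\mapsto g^\dagger=\tau\gamma(g)^{-1}g^\top$ preserves the real points of $\X_k(t)$, and $f(g^\dagger)=\sum\varphi_j(g)$. The point $g_*^\dagger$ commutes with $\f$ and has $f=h\ell_k$. By Lemma \ref{lem_cox}(2) it has the same cocharacter as $g_*$, so $g_*^\dagger=g_*$. Therefore $\dagger$ preserves the component $\X_k(t)_{>0}$, and $\sum\varphi_j\ge h\ell_k$ there.

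Finally, $a\in\exp\h_\R$ acts on this component by $g\mapsto ag\,\tau^{-1}a^{-1}\tau$, multiplying $\varphi_j$ by $a^{\alpha_j}$. Take $a^{\alpha_j}=q_j\kappa^{-1/h}$.
\end{proof}

\section{The Baxter operators}\label{sec_baxter}

Let $\phi\ne0$ be an $L^2$ solution of \eqref{eq_system}, and let $\Phi$ be as in \eqref{eq_Phi}. The function $\phi$ is analytic, and all its derivatives are bounded on $\h_\R$.

\subsection{Integration over the crystal}

Given a point of $\tilde\Y$ and a point of $\Gr$, modify the bundle at $t$ by the latter, and at $\infty$ by $\tau$. The second step is an automorphism of $\Y$, because $\tau$ normalizes $K^-$, and it preserves the character $\sum\chi_j^-$. We obtain a map $\tilde\Y\times\Gr\to\Y$, invariant under the diagonal action of $\mathfrak l$. It pulls back half-densities to half-densities tensored with $\mathcal L$ \cite{BD}. So $\Phi$ pulls back to an $\mathfrak l$-invariant section $\tilde\Phi$.

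Start from the point $(e^{-x},1)$ with its standard trivialization at $t$, and modify by $g\in\X_k(t)$. The result is $(g^{-1}e^{-x},g^{-1}\tau)\in\Y^\circ$. Its first coordinate is $x+\log\gamma(g)$, and
\[
s_j^+=-e^{\alpha_j(x)}\varphi_j(g),\qquad\sum_js_j^-=-f(g).
\]
Up to the half-density factor, the value of $\tilde\Phi$ is thus the integrand of \eqref{eq_Q}.

A section $m$ of $\mathcal I_{-\lambda}$ is, on the orbit, a top form times a differential operator. So $m$ and $\tilde\Phi$ pair to give a top form on the chart $(\C^\times)^N$, defined up to an exact form. All forms involved are finite sums of terms
\begin{equation}\label{eq_terms}
(\text{monomial in }b,\ t,\ e^x)\cdot\exp\Big(-f-\sum q_j\varphi_j\Big)\cdot(\text{a derivative of }\phi)(x+\log\gamma),
\end{equation}
times wedge products of the $d\log b_m$. By Proposition \ref{prop_pos}, these terms and their derivatives decay faster than any monomial on $\R_{>0}^N$. So the integral $\mathsf I(m)$ over $\R_{>0}^N$ converges, exact forms contribute nothing, and we may differentiate in the parameters. An infinitesimal motion of the contour changes the integrand by an exact form. The invariance of $\tilde\Phi$ therefore says that
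\[
m\mapsto\mathsf I(m)
\]
is a homomorphism of $\mathfrak l$-modules, from $\Gamma(\Gr,\mathcal I_{-\lambda})$ to half-densities on $\tilde\Y$ along the positive real locus.

\begin{prop}\label{prop_flat}
For fixed $x\in\h_\R$, the functional $m\mapsto\mathsf I(m)(x,t)$ on $\mathcal V_{-\lambda}$ is a flat section $\Psi_x(t)$ of $\nabla_E$ in $V_k$ or its dual, on the half-line $\epsilon_kt>0$. For some $n$,
\[
\Psi_x(t)=O\big(|t|^ne^{-h\ell_k|t|^{1/h}}\big)\ \text{ at }\infty,\qquad
\Psi_x(t)=O\big(|t|^{-n}e^{-h\ell_k|\kappa/t|^{1/h}}\big)\ \text{ at }0 .
\]
\end{prop}

\begin{proof}
For $m\in\mathcal V_{-\lambda}$, the integral $\mathsf I(m)$ does not depend on the trivialization. Modification at $t$ and $\infty$ commutes with the action of $\hat\g$ at any other point $t'$. So $\mathsf I(m)$ is an eigenfunction of $S_l(t')$ with the same eigenvalue as $\Phi$. This identity is a Laurent polynomial in $t'$, so it holds at $t'=t$ with all derivatives. By Proposition \ref{prop_toda}, $\mathfrak z$ acts on $\mathsf I(m)$ by evaluation at $\nabla_E$. Since $\mathsf I$ is $\mathfrak z$-linear and commutes with $\operatorname{Der}\C[[u]]$, Theorem \ref{thm_BD}(2) shows that $\Psi_x$ is a flat section.

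For the estimates, rescale \eqref{eq_terms} to $|t|=1$ by \eqref{eq_scale}. The exponent becomes $-sf-s^{-1}\sum q_j\varphi_j$, with $s=|t|^{1/h}$. For $s\ge1$, use $sf\ge(s-1)h\ell_k+f$. For $s\le1$, use the last part of Proposition \ref{prop_min}. By \eqref{eq_proper}, the integral of $e^{-sf}$ against a monomial is at most a power of $s^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_Q}}

Take $m=m_0$. It involves no transverse derivatives and vanishes nowhere, so its integrand is a single term \eqref{eq_terms} with no derivative on $\phi$. The monomial in $b$ defines $\Omega$, and
\[
\mathsf I(m_0)(x,t)={\rm const}\cdot|t|^{a}e^{v(x)}Q_k(t)\phi(x)
\]
for some $a$ and some $v\in\h^*$. As $|t|\to\infty$, the rescaled measure $e^{-sf}\Omega$ concentrates at $g_*$, where $\gamma=1$. Hence
\begin{equation}\label{eq_laplace}
Q_k(t)\phi(x)\Big/\int e^{-f}\Omega\ \longrightarrow\ \phi(x).
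\end{equation}
In particular $\Psi_x\neq0$ whenever $\phi(x)\ne0$.

By \eqref{eq_growth} and Lemma \ref{lem_cox}(2), the flat sections with the decay of Proposition \ref{prop_flat} at $\infty$ span at most a line. So $Q_k(t)\phi(x)$ is a function of $t$ times a function of $x$. By \eqref{eq_laplace}, the second function is $\phi$. Finally, $Q_k(t)$ is bounded, since it is dominated by an average of translations against the finite measure $e^{-f}\Omega$. All the $Q_k(t)$ are diagonal in a basis of joint eigenfunctions, so they commute. \qed

\subsection{The quantization condition is necessary}\label{sec_nec}

The line spanned by $\Psi_x$ corresponds, at each end, to the unique weight of fastest decay. That weight remains the fastest in nearby directions. So the continuation of the line to the upper half-plane is the highest weight line of $B_\infty$, and also that of $B_0$. As $k$ varies we get all fundamental representations, and these lines determine a flag. Therefore $B_0(E)=B_\infty(E)$.

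\section{The Toda system at infinity}\label{sec_infinity}

\subsection{The leading term}

Let $\bar H_l(p,q)$ be the top-degree part of $H_l$, so that $\bar H_l(p,0)=P_l(p)$. Choose homogeneous polynomials $c_1=1,\dots,c_{|W|}$ that form a basis of $\C[p]$ over $\C[p]^W$. They also form a basis of $\C[p,q]$ over $\C[q,\bar H_1,\dots,\bar H_r]$. By induction on degree, \eqref{eq_system} is equivalent to a flat system
\begin{equation}\label{eq_first}
\partial_v\bu=A_v(q,E)\bu\quad(v\in\h),\qquad\bu=(c_n(\partial)\phi)_n,
\end{equation}
with polynomial coefficients. Its space of solutions $S$ has dimension $|W|$. With $\partial_v=\sum\alpha_j(v)q_j\partial/\partial q_j$, the system makes sense along all $T$-orbits in $\C^{r+1}$.

Put $R=(\sum|q_j|)^{1/2}$, $\hat q=q/R^2$, and $\bw=(R^{-\deg c_n}u_n)_n$. For large $R$, counting degrees gives
\begin{equation}\label{eq_lead}
\partial_v\bw=R\big(A_v^0(\hat q)+O(R^{-1})\big)\bw\qquad(v\in\h_\R),
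\end{equation}
where $A^0_v(\hat q)$ is the matrix of multiplication by $p(v)$ on $\C[p]/(\bar H_l(p,\hat q))$. As $x\to\infty$ in $\h_\R$, every limit point of $\hat q$ is non-negative, with support a proper subset of $\hat I$.

For $\emptyset\ne J\subsetneq\hat I$, let $W_J\subset W$ be generated by the reflections in $\alpha_j$, $j\in J$. Let $\rho_J$ be the vector in the span of these roots with $\alpha_j(\rho_J)=1$ for $j\in J$. Then $\alpha_j(\rho_J)\le0$ for $j\notin J$.

\begin{lem}\label{lem_PF}
Let $\hat q\ge0$ have support $J$. There is a real $p_*=p_*(\hat q)$ such that $-p_*$ is a joint eigenvalue of the $A^0_v(\hat q)$, of multiplicity $|W|/|W_J|$. If $\alpha_j(v)>0$ for all $j\in J$, then $p_*(v)>0$, and all other joint eigenvalues $p$ satisfy $\re p(v)>-p_*(v)$.
\end{lem}

\begin{proof}
Let $\g_J$ be the reductive subalgebra with Cartan subalgebra $\h$ and simple roots $\alpha_j$, $j\in J$. By the proof of Proposition \ref{prop_toda}, $\bar H_l(p,\hat q)=P_l(L)$, where $L=p+\sum_{j\in J}(\e_j-\hat q_j\f_j)|_{z=1}\in\g_J$. Thus $(\bar H_l)$ is the composite $\h\to\h/W_J\to\h/W$, where the first map takes the $\g_J$-invariants of $L$.

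By Kim's theorem \cite{Ki}, the zero fiber of the first map is the spectrum of the quantum cohomology of the flag variety dual to $\g_J$, at positive quantum parameters. The function $p(v)$ is an ample class. By the quantum Chevalley formula \cite{FW}, it acts in the Schubert basis by a non-negative matrix, whose $(w,ws_j)$ entries are positive. By Perron--Frobenius, its spectral radius is a simple eigenvalue. The corresponding point $p_*$ is reduced, and it is independent of $v$ because these matrices commute.

The zero fiber of the second map is one point, of length $|W|/|W_J|$. Finally, the equations are invariant under $p\mapsto-p$.
\end{proof}

\subsection{Decaying solutions}

We use the stability of exponential dichotomies \cite{Co}. Let $A$ be a matrix with no eigenvalue of real part $\eta$, and let $V^-$ be the sum of its generalized eigenspaces with real part less than $\eta$. Suppose $A(\mathsf s)$ is uniformly close to $A$ for $\mathsf s\geq0$. Then the solutions of $\bw'=A(\mathsf s)\bw$ which are $O(e^{\eta\mathsf s})$ have initial values in a subspace close to $V^-$, of the same dimension. This subspace is holomorphic in any parameters, and the bound is uniform. The directions of all other solutions eventually stay away from $V^-$.

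Let $q\in\C^{r+1}$ have $q_j>0$ for $j\in J$, the other coordinates being arbitrary. Flow for time $s\to\infty$ in the direction $\rho_J$. Then $\hat q$ converges to a point with support $J$. In the variable $\mathsf s=\int R\,ds$, the system \eqref{eq_lead} tends to one with constant coefficients. Let $S_J(q)$ be the space of solutions with the smallest exponent, $-p_*(\rho_J)$. It has dimension $|W|/|W_J|$. Using $e^{s/2}$ in place of $R$, we see that it extends to a subbundle which is holomorphic in $E$, and in $q$ near such points.

This subbundle is horizontal. Indeed, take a holomorphic family $\bu(q,s)$ of these solutions. By flatness, $(\partial_v-A_v)\bu$ is again a solution along the ray. By Cauchy's estimate, it obeys the same bound up to a power of $e^s$. So we obtain a subspace $S_J\subset S$, independent of the real base point. It is holomorphic on
\[
\mathcal P=\{(E,\kappa):E\in\C^r,\ \kappa\neq0,\ |\arg\kappa|<\varepsilon\}
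\]
for a small $\varepsilon>0$. We write $S_j$ for $S_{\{j\}}$.

\begin{prop}\label{prop_SJ}
Let $\kappa>0$.
\begin{enumerate}
\item If $j\in J$, then $S_J\subset S_j$.
\item A solution which lies in $S_J$ for every maximal $J$ is in $L^2(\h_\R)$.
\item Every $L^2$ solution lies in the line $S_I$.
\end{enumerate}
\end{prop}

\begin{proof}
We first prove the following claim. Let $0\neq\phi\in S_J$. Let $x_n\to\infty$ be real points along which $\hat q\to\hat q^0$ and $\bw/|\bw|\to\bw^0$, where $\hat q^0$ is supported in $J$. Then $\bw^0$ is a generalized eigenvector for $-p_*(\hat q^0)$.

On the whole ray $x_n+\R_{\ge0}\rho_J$, the vector $\hat q$ is within $o(1)$ of $\hat q^0$. Take $A=A^0_{\rho_J}(\hat q^0)$, and $\eta$ slightly larger than $-p_*(\hat q^0)(\rho_J)$. For large $n$, the smallest exponent on the ray is less than $\eta$. So the direction of $\bw(x_n)$ approaches $V^-$, which proves the claim.

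Part (1) follows by applying the claim along a ray with direction $\alpha_j^\vee$.

For (2), put $v=x/|x|$. We show that there is an $L$ such that, for all large $x$,
\[
|\bw(x+sv/R(x))|\le\tfrac12|\bw(x)|\quad\text{for some }s\in[1,L].
\]
If not, take a sequence $x_n\to\infty$ for which this fails with $L=n$, and along which $v$, $\hat q$, and $\bw/|\bw|$ converge. The ratio of the two norms tends to $|\exp(sA_v^0(\hat q^0))\bw^0|$. For $j$ in the support of $\hat q^0$, we have $\alpha_j(v)=\max_{j'}\alpha_{j'}(v)>0$. By the claim and Lemma \ref{lem_PF}, the limit tends to $0$ as $s\to\infty$, a contradiction. Iterating along rays shows that $\bw$ decays faster than any exponential.

For (3), extend $p_*$ homogeneously to all $q_1,\dots,q_r>0$, with $q_0=0$. Its graph over $\h_\R$ is a smooth piece of the zero set of the Poisson-commuting functions $\bar H_l|_{q_0=0}$, so it is Lagrangian. By homogeneity, $p_*=d\mathcal S$ with $\mathcal S=2p_*(\rho_I)$. The equation $\bar H_1=0$ gives $\frac12|d\mathcal S|^2=\sum_{j\in I}a_jq_j$, which is less than the potential. By Agmon's estimate \cite{Ag}, $e^{(1-\varepsilon')\mathcal S}\phi\in L^2$ for every $\varepsilon'>0$. Elliptic estimates on balls of radius $1/R$ give $|\bw|=O(e^{-(1-2\varepsilon')\mathcal S})$ along a ray with direction $\rho_I$. So $\phi$ has the smallest exponent on this ray.
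\end{proof}

Part (3) is the uniqueness statement of Theorem \ref{thm_main}.

\section{Proof that the quantization condition is sufficient}\label{sec_converse}

The translations $x\mapsto x+2\pi\ii\beta$, for $\beta\in P^\vee$, give commuting operators $\bM_\beta$ on $S$. Their joint eigenvalues are points of $\check T=\operatorname{Hom}(P^\vee,\C^\times)$. We first work at small coupling.

\subsection{Floquet solutions}

Fix a generic $\sigma^0\in\ii\h^*_\R$, and put $E^0=(P_l(\sigma^0))_l$. Until \S\ref{sec_end}, $(E,\kappa)$ is near $(E^0,0)$. A \emph{unit} is a nowhere vanishing holomorphic function on a full neighborhood of this point.

Consider \eqref{eq_first} for $q$ in a small polydisc. For a generic $\beta$, the monodromy $\bM_\beta$ is holomorphic in $(q,E)$ and has distinct eigenvalues. Diagonalize it holomorphically. Since it is horizontal, the connection becomes diagonal too. Expand the connection in monomials $q^n$. By flatness, the terms with $\sum n_j\alpha_j\neq0$ are exact, and the others depend only on $\kappa$. We obtain a basis of solutions
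\begin{equation}\label{eq_floq}
\Phi_\mu=e^{\mu(x)}F_\mu(q,E),
\end{equation}
where the $F_\mu$ form a holomorphic frame on the polydisc. The exponents $\mu$ are holomorphic in $(E,\kappa)$, and at $\kappa=0$ they are the solutions of $P_l(\mu)=E_l$. Let $\sigma$ be the exponent near $\sigma^0$. We may use $(\sigma,\kappa)$ as coordinates.

\begin{lem}\label{lem_W}
The exponents form the orbit $W\sigma$.
\end{lem}

\begin{proof}
Fix $j\in I$ and a very general exponent $\mu$. Replace $q_{j'}$ by $\eta e^{\alpha_{j'}}$ for $j'\ne j$, so that $\kappa$ is a power of $\eta$. It suffices to show that $\mu$ and $s_j\mu$ give the same $E$, as a formal series in $\eta$.

At $\eta=0$, the operator $H$ has eigenfunctions $\psi_\nu=e^{\nu^\perp(x)}I_{\nu(\alpha_j^\vee)}(c\sqrt{q_j})$. Here $\nu^\perp$ is the projection orthogonal to $\alpha_j$, $I_a$ is the modified Bessel function, and $c>0$ is a constant. For $\nu\in\mu+Q$ the eigenvalues are distinct. So the formal eigenfunction of $H$ deforming $\psi_\mu$ is unique up to a scalar series, and it is the expansion of $\Phi_\mu$.

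Since $\alpha_{j'}(\alpha_j^\vee)\le0$, the recurrence $2aI_a(y)/y=I_{a-1}(y)-I_{a+1}(y)$ shows that $e^{\alpha_{j'}}\psi_\nu$ is a finite combination of the $\psi_{\nu'}$. So the perturbation series has the form $\sum\eta^nD_n\psi_\mu$, where each $D_n$ is an algebraic differential operator on $T$. By the irreducibility of Bessel's equation, $\psi_\mu$ and $\psi_{s_j\mu}$ are annihilated by the same such operators. Hence $\sum\eta^nD_n\psi_{s_j\mu}$ is a joint eigenfunction with the same $E$.
\end{proof}

\subsection{An action of the affine Weyl group}

Realize $W_{\rm aff}=W\ltimes Q^\vee$ so that $s_\theta s_0$ is translation by $\theta^\vee$. Recall that $\check T_{\rm ad}=\operatorname{Hom}(Q^\vee,\C^\times)=\h^*/2\pi\ii P$.

\begin{prop}\label{prop_aff}
For $(E,\kappa)\in\mathcal P$ near $(E^0,0)$, the group $W_{\rm aff}$ acts on $S$. It permutes the lines $\C\Phi_\mu$ through $W$, and $S_J$ is the common fixed space of the $s_j$, $j\in J$. The translations act on $\Phi_{w\sigma}$ by the character $wC'$, where
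\begin{equation}\label{eq_hol}
C'=\exp\big(\sigma\log\kappa+U(\sigma,\kappa)\big)\in\check T_{\rm ad}
\end{equation}
and $U$ is holomorphic near $(\sigma^0,0)$.
\end{prop}

\begin{proof}
If $\alpha_j(\beta)=0$, the loop defining $\bM_\beta$ keeps $q_j$ positive, so $\bM_\beta$ preserves $S_j$. By Lemma \ref{lem_W}, the joint eigenspaces of these operators are the planes $\C\Phi_\mu+\C\Phi_{s_j\mu}$. So $S_j$ is the sum of its intersections with these planes.

When $q_{j'}=0$ for all $j'\neq j$, each intersection is spanned by a Macdonald function $K_a$, which involves both $I_a$ and $I_{-a}$. Near such a point the intersection is therefore spanned by $F_\mu+c(q,E)F_{s_j\mu}$, with $c$ holomorphic and nonzero. Since $S_j$ is horizontal, $c\,q_j^{\mu(\alpha_j^\vee)}$ is constant along $T$-orbits. It is then a power series in $\kappa$, because the $a_{j'}$ with $j'\neq j$ have no common factor. So $S_j$ is the fixed space of a unique involution $s_j$ that exchanges the lines $\C\Phi_\mu$ and $\C\Phi_{s_j\mu}$, and
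\begin{equation}\label{eq_sj}
s_j\Phi_\mu={\rm unit}\cdot\Phi_{s_j\mu}\ \ (j\ne0),\qquad
s_0\Phi_\mu={\rm unit}\cdot\kappa^{\mu(\theta^\vee)}\Phi_{s_\theta\mu}.
\end{equation}

Each $W_J$-orbit of exponents supports at most one line of vectors fixed by all $s_j$, $j\in J$. There are $|W|/|W_J|$ orbits. By Proposition \ref{prop_SJ}(1), which extends to complex $\kappa$ by analyticity, the fixed space contains $S_J$. So it equals $S_J$, and every orbit supports a fixed vector. The components of these vectors form a basis of $S$ which the $s_j$ permute as they permute the exponents. Hence the Coxeter relations hold within every proper subset $J$, and these are all the relations of $W_{\rm aff}$.

By \eqref{eq_sj}, $C'(\beta)={\rm unit}\cdot\kappa^{\sigma(\beta)}$ for $\beta\in W\theta^\vee$. These coroots generate $Q^\vee$, which gives \eqref{eq_hol}.
\end{proof}

Let $c\in\h^*$ be any logarithm of $C'$. For $v\in\h_\R$, let $U_v^c$ act on $\Phi_{w\sigma}$ by $e^{(wc)(v)}$. These operators extend the action to $W\ltimes\h_\R$. For maximal $J$, let $o_J\in\h_\R$ be the common fixed point of the affine reflections $s_j$, $j\in J$. Translation by $-o_J$ conjugates these reflections into $W$, so
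\begin{equation}\label{eq_key}
U^c_{o_J}S_I\subset S_J .
\end{equation}

\subsection{Comparison with the oper}

\begin{prop}\label{prop_compare}
Near $(E^0,0)$, the pair $(M,C)$ is conjugate to $(e^{2\pi\ii\sigma},C')$.
\end{prop}

\begin{proof}
The coefficients of \eqref{eq_oper} are polynomials in $z_1=z$ and $z_2=\kappa/z$. The argument for \eqref{eq_floq} gives a $\check G$-valued gauge transformation, holomorphic in $E$ and small $(z_1,z_2)$, to the form $d+\sigma'\,dz/z$. Here $\sigma'=\sigma+O(\kappa)$ is holomorphic, and $M=e^{2\pi\ii\sigma'}$.

As a flag in the fiber at a fixed small $z_1\in\ii\R_{>0}$, $B_\infty$ is holomorphic in $z_2$ at $0$. Likewise, at a fixed $z_2$, $B_0$ is holomorphic in $z_1$ at $0$. So in the flat frame $z^{-\sigma'}$, both $B_\infty$ and $\kappa^{-\sigma'}B_0$ are holomorphic at $\kappa=0$. Each is still in Coxeter position with its image under $M$ there, since the singular point defining it is still present. By the proof of Lemma \ref{lem_C},
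\[
C=\exp\big(\sigma'\log\kappa+U'(\sigma,\kappa)\big)
\]
with $U'$ holomorphic. Put $Y=(\sigma'-\sigma)\log\kappa+U'-U$.

Fix $\sigma^1\in\ii\h_\R^*$ near $\sigma^0$. For small $\kappa>0$, choose $n\in P$ with $2\pi\ii n=\sigma^1\log\kappa+O(1)$. By the contraction principle, the equation
\[
\sigma=\big(2\pi\ii n-U(\sigma,\kappa)\big)/\log\kappa
\]
has a solution $\sigma_\kappa$, and $\sigma_\kappa\to\sigma^1$ as $\kappa\to0$. At $(\sigma_\kappa,\kappa)$ we have $C'=1$. By \eqref{eq_key} with $c=0$ and Proposition \ref{prop_SJ}(2), there is an $L^2$ eigenfunction. By \S\ref{sec_nec}, $C=1$. That is,
\[
Y(\sigma_\kappa,\kappa)\in2\pi\ii P .
\]

Letting $\kappa\to0$ gives $(U'-U)(\sigma^1,0)\in2\pi\ii P$ for all such $\sigma^1$. So $(U'-U)(\cdot,0)$ is a constant in $2\pi\ii P$, which we subtract from $U'$. Then $Y(\sigma_\kappa,\kappa)=0$ for all small $\kappa$.

Suppose $Y$ is not identically zero, and let $\kappa^m(Y_1(\sigma)\log\kappa+Y_2(\sigma))$ be its first nonzero term. Dividing by $\kappa^m\log\kappa$ and letting $\kappa\to0$ shows that $Y_1(\sigma^1)=0$ for all $\sigma^1$, so $Y_1=0$. Dividing by $\kappa^m$ then shows that $Y_2=0$, a contradiction. Hence $\sigma'=\sigma$ and $U'=U$.
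\end{proof}

\subsection{Conclusion of the proof}\label{sec_end}

For $(E,\kappa)\in\mathcal P$, let $m\in\check T$ be conjugate to the semisimple part of $M$. For every regular function $F$ on $\check T$, the characteristic polynomial of $F(\bM)$ is $\prod_w(y-F(wm))$. This holds at small coupling by Proposition \ref{prop_compare}, and on all of $\mathcal P$ because both sides are holomorphic.

Let $\mathcal P^\circ\subset\mathcal P$ be the locus where the $wm$ are distinct. It is the complement of a proper analytic subset, so it is dense and connected. Consider the pairs $(m,c)\in\check T\times\h^*$ for which $(M,C)$ is conjugate to $(m,e^c)$. They form a covering space of $\mathcal P^\circ$. On it, let $U_v^c$ act by $e^{(wc)(v)}$ on the joint eigenline of the $\bM_\beta$ with eigenvalue $wm$. The inclusion \eqref{eq_key} is an analytic condition, and it holds on every sheet over a nonempty open set. Therefore it holds on the whole covering.

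Now suppose that $C=1$ at a point $(E^*,\kappa^*)$ with $\kappa^*>0$. This point need not lie in $\mathcal P^\circ$. Let $\operatorname{ch}_1,\dots,\operatorname{ch}_r$ be the fundamental characters of $\check G$, and regard their gradients as equivariant maps $\check G\to\check\g$. By Lemma \ref{lem_C}, $M$ is regular, so the gradients at $M$ form a basis of the Lie algebra of its centralizer \cite[Thm.~1.5]{St2}. Near $(E^*,\kappa^*)$ we can thus write
\[
C=\exp\Big(\sum_lc_l\,\nabla\!\operatorname{ch}_l(M)\Big),
\]
where the $c_l$ are holomorphic and vanish at $(E^*,\kappa^*)$.

At nearby points of $\mathcal P^\circ$, take $c=\sum c_l\nabla\!\operatorname{ch}_l(m)$. Then
\[
U_v^c=\exp\Big(\sum_lc_lF_{l,v}(\bM)\Big),
\]
where $F_{l,v}(m)=\nabla\!\operatorname{ch}_l(m)(v)$ is a regular function on $\check T$. The right side is holomorphic across $(E^*,\kappa^*)$, and it equals the identity there. Passing to the limit in \eqref{eq_key} gives $S_I\subset S_J$ for every maximal $J$. By Proposition \ref{prop_SJ}(2), the line $S_I$ consists of $L^2$ solutions. This completes the proof of Theorem \ref{thm_main}. \qed

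\end{document}
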